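# Beyond the Weyl bound for trilinear periods on almost every hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_1,f_2$ be holomorphic modular forms of equal weight for a cocompact lattice $\Gamma<\mathrm{PSL}_2(\mathbf R)$. The normalized coefficients of $f_1\overline{f_2}$ in a Laplace eigenbasis are known to satisfy the Weyl bound $|\widetilde C_r|^2\lesssim t_r^{4/3+\varepsilon}$. We lower this exponent for almost every $\Gamma$ in each Teichmüller space of positive dimension. For almost every surface with few short loops, we prove the sharp Lindelöf-on-average bound in windows as short as $1/\log T$, which gives $|\widetilde C_r|^2\lesssim t_r/\log t_r$. This covers Weil–Petersson random surfaces of large genus with probability tending to $1$.

## 1. Introduction

Write $\mathbf H$ for the upper half-plane and $G=\mathrm{PSL}_2(\mathbf R)$. Fix a cocompact lattice $\Gamma<G$, and give $\Gamma\backslash\mathbf H$ its hyperbolic probability measure. Take holomorphic forms $f_1,f_2$ for $\Gamma$ of weight $2k\ge2$, with $\|y^kf_i\|_2=1$. Take also a real orthonormal Laplace eigenbasis $\varphi_0=1,\varphi_1,\dots$, with increasing eigenvalues $\lambda_r=s_r(1-s_r)$, where $s_r=\sigma_r+it_r$, $\sigma_r\ge\frac12$ and $t_r\ge0$. The trilinear periods and their normalizations are
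$$C_r=\langle y^{2k}f_1\overline{f_2},\varphi_r\rangle,\qquad \widetilde C_r=\begin{cases}C_r,&t_r\le1,\\ t_r^{1-2k}e^{\pi t_r/2}C_r,&t_r>1.\end{cases}$$
Adve, Bonifacio, Kravchuk, Mazáč, Pal, Radcliffe and Rogelberg [ABK+] proved the Weyl bound
$$\sum_{|t_r-T|\le T^{1/3}}|\widetilde C_r|^2\lesssim_\varepsilon T^{4/3+\varepsilon}.$$
They explain in their Remark 7.9 why their method cannot pass the exponent $\frac43$. We pass it for almost every lattice, in the sense of Lebesgue measure on Teichmüller space.

**Theorem 1.1 (Sub-Weyl bound).** *Let $\mathcal T$ be the Teichmüller space of a cocompact lattice other than a triangle group. For almost every $\Gamma\in\mathcal T$ there is $\eta>0$ such that, for all $k,f_1,f_2$ and $T\ge1$,*
$$\sum_{|t_r-T|\le1}|\widetilde C_r|^2\lesssim T^{4/3-\eta}.$$

Much more is true when there are few short loops. Call a torsion-free $\Gamma$ *$(\ell,R)$-sparse* if its systole exceeds $\ell$ and, for every $p\in\mathbf H$, the elements $\gamma\in\Gamma$ with $d(p,\gamma p)\le R$ lie in a cyclic subgroup. For instance, this holds if the systole exceeds $\max(\ell,R)$.

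**Theorem 1.2 (Lindelöf on average in logarithmic windows).** *For every $\ell>0$ there is $R>0$ such that the following holds in every genus, for almost every $(\ell,R)$-sparse $\Gamma$ and all $k,f_1,f_2$. For large $T$,*
$$\sum_{|t_r-T|\le H}|\widetilde C_r|^2\lesssim TH\qquad\text{whenever}\qquad\frac1{\log T}\le H\le T.\tag{1.1}$$
*In particular $|\widetilde C_r|^2\lesssim t_r/\log t_r$ for large $r$. If $f_1=f_2$ and $0\le H\le T/2$, then with $\eta=\min(\frac1{10},1-\sigma_1)$,*
$$\sum_{|t_r-T|\le H}|\widetilde C_r|^2=\frac{8\pi}{((2k-1)!)^2}\,TH+O\Big(\frac T{\log T}+HT^{1-\eta}\Big).\tag{1.2}$$

**Corollary 1.3 (Random surfaces).** *The Weil–Petersson probability that a closed surface of genus $g$ satisfies the conclusions of Theorem 1.2 tends to $1$ as $g\to\infty$.*

*Proof.* For small fixed $\ell$ and large $g$, the systole is at most $\ell$ with probability $O(\ell^2)$ [Mi, Theorem 4.2]. By [MT], the surface is $(\frac12\log g)$-tangle-free with probability $1-o(1)$. On such a surface, every loop at $p$ of length less than $\frac14\log g$ is homotopic to a power of the shortest loop at $p$ [MT]. So the surface is $(\ell,R)$-sparse with probability $1-O(\ell^2)-o(1)$. Now let $\ell\to0$. ∎

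**Remark 1.4 (Sharpness).** By (1.2), the bound (1.1) is attained for $f_1=f_2$ once $H\log T$ is large. The scale $1/\log T$ is also the shortest at which the distribution of the $t_r$ themselves is understood; see [ABK+, Remark 7.9].

**Remark 1.5 (What is not proved).** We do not obtain a sub-Weyl bound for every $\Gamma$. The exceptional null sets may contain the arithmetic lattices, so no new bound for $L$-functions follows. The exponent $\eta$ in Theorem 1.1 is not explicit.

The table compares the resulting bounds for a single coefficient.

| Citation | Lattices | Forms | Bound for $\lvert\widetilde C_r\rvert^2$ |
|---|---|---|---|
| [BR] | all | Maass | $t_r^{5/3+\varepsilon}$ |
| [BJN] | $\mathrm{PSL}_2(\mathbf Z)$ | Hecke eigenforms | $t_r^{4/3+\varepsilon}$ |
| [ABK+] | all | holomorphic | $t_r^{4/3+\varepsilon}$ |
| **Theorem 1.1** | almost all | holomorphic | $t_r^{4/3-\eta}$ |
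| **Theorem 1.2** | almost all sparse | holomorphic | $t_r/\log t_r$ |

Recent work on the related Rankin–Selberg moments [Wa] also stops at windows of length $T^{1/3}$. In hyperbolic counting problems, square-root cancellation has been obtained for a fixed lattice and almost every base point [CD], [Vo]. Here there is no base point, and we move the lattice instead.

Our algebraic input is the four-point formula of Kravchuk, Mazáč and Pal [KMP], as presented in [ABK+]. The large values estimate of Section 6 is an analogue of Heath-Brown's twelfth moment bound [HB]. Section 8 uses Rudin's argument for $\Lambda(2q)$ sets [Ru], and iterates it over scales as Łaba and Wang do for Cantor sets [LW].

### 1.1. Organization

Section 2 recalls the crossing equation, and Section 3 describes the strategy. Section 4 sets up the deformations. Section 5 deduces both theorems from three propositions, which are proved in Sections 6, 7 and 8.

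### 1.2. Notation

We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$. A quantity is *negligible* if it is $O_n(T^{-n})$ for every $n$. Constants may depend on $k$ and $\Gamma$. Unless stated otherwise, they are uniform for $\Gamma$ in compact subsets of $\mathcal T$. Haar measure gives $\Gamma\backslash G$ volume $1$.

*By polarization, we assume from now on that $f_1=f_2=f$.* Put
$$\mathcal M(t,H)=\sum_{t_r>1,\ |t_r-t|\le H}\widetilde C_r^2.$$

## 2. The crossing equation

Let $f|g$ be the weight $2k$ slash action, and let $F(g)=(f|g)(i)$, a bounded function on $\Gamma\backslash G$. If $b_p\in G$ is the affine map taking $i$ to $p$, then $(f|g)(p)=(\operatorname{Im}p)^{-k}F(gb_p)$. In half-plane coordinates, [ABK+, Theorem 3.7] says that
$$\int_{\Gamma\backslash G}\prod_{j=1}^2(f|g)(z_j)\overline{(f|g)(w_j)}\,dg=\prod_{j=1}^2\Big(\frac{2i}{z_j-\bar w_j}\Big)^{2k}\sum_rC_r^2\,{}_2F_1(s_r,1-s_r;1;\zeta),$$
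where $\zeta=\frac{(z_1-z_2)(\bar w_1-\bar w_2)}{(z_1-\bar w_1)(z_2-\bar w_2)}$. The sum converges absolutely and locally uniformly. Using the Legendre function $P_{s-1}(1-2\zeta)={}_2F_1(s,1-s;1;\zeta)$, define
$$\mathcal G(\theta)=\sum_rC_r^2P_{s_r-1}(-\cos\theta),\qquad\theta=x+i\tau,\quad0<x<2\pi.$$
Put $p_1=e^{ix/2}$, $p_2=-e^{-ix/2}$, $p_3=e^\tau p_2$ and $p_4=e^\tau p_1$. The choice $(z_1,z_2,w_1,w_2)=(p_1,p_3,p_2,p_4)$ gives
$$\sin^{4k}(x/2)\,\mathcal G(x+i\tau)=\int_{\Gamma\backslash G}F(gb_{p_1})\overline{F(gb_{p_2})}F(gb_{p_3})\overline{F(gb_{p_4})}\,dg.\tag{2.1}$$
In particular $|\mathcal G(\theta)|\lesssim x^{-4k}$ for $x\le\pi$. Exchanging $z_1$ and $z_2$ gives the crossing equation [ABK+, Corollary 3.9]:
$$\mathcal G(\theta)=\sin^{-4k}(\theta/2)\sum_rC_r^2P_{s_r-1}(\cosh\omega),\qquad\omega=-2\log\tan(\theta/4).\tag{2.2}$$

We first pass from $\mathcal G$ to a Dirichlet series. Set
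$$\mathcal D(\theta)=\frac12\sum_{t_r>1}\widetilde C_r^2t_r^{4k-3}e^{-t_r\theta},\qquad\mathcal K(\theta,u)=\frac{\sin(\theta+u)}{2\sqrt{\sin(\theta+u/2)}\sqrt{\sin(u/2)}}.$$

**Lemma 2.1 (Abel transform).** *For $0<x<\frac14$,*
$$\mathcal D(\theta)=\int_0^1\mathcal K(\theta,u)\mathcal G(\theta+u)\,du+\mathcal R(\theta),\tag{2.3}$$
*where $\mathcal R$ is holomorphic and $O(e^{2|\tau|})$ on the strip $|x|<\frac14$.*

*Proof.* The Mehler–Dirichlet formula is
$$P_{-1/2+it}(\cos\alpha)=\frac{\sqrt2}\pi\int_0^\alpha\frac{\cosh(t\beta)\,d\beta}{\sqrt{\cos\beta-\cos\alpha}}.$$
Apply Abel inversion and sum over $r$. For real $\theta$ all terms are nonnegative, and we get
$$\sum_rC_r^2\frac{\sinh(\nu_r(\pi-\theta))}{\nu_r}=\frac12\int_\theta^\pi\frac{\mathcal G(\phi)\sin\phi\,d\phi}{\sqrt{\sin\frac{\phi+\theta}2}\sqrt{\sin\frac{\phi-\theta}2}},\qquad i\nu_r=s_r-\tfrac12.$$
The left side differs from $\mathcal D$ by a function with the properties required of $\mathcal R$. The integral along the segment from $\theta+1$ to $\pi$ has these properties too, since there $\mathcal G$ is bounded and both sines in the denominator have real part $\gtrsim1$. The rest is the integral in (2.3). Continue analytically in $\theta$. ∎

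For $|\tau|\le1$ we have $|\mathcal K|\lesssim u^{-1/2}(|\theta|+u)^{1/2}$. Hence $\mathcal D(1/T)\lesssim T^{4k-1}$, which recovers the convexity bound with a uniform constant:
$$\sum_{t_r\le T}\widetilde C_r^2\lesssim T^2.\tag{2.4}$$

Write $\mathcal G=\mathcal G_1+\mathcal G_2$, according as $t_r\le1$ or $t_r>1$ in (2.2). Let $Z(w)=\sum_{t_r>1}\widetilde C_r^2t_r^{4k-5/2}e^{it_rw}$.

**Lemma 2.2 (The crossed channel).** *Let $|\theta|\le2$ and $N=|\theta|/x$. Then $|\mathcal G_1|\lesssim|\theta|^{-4k}$, and for fixed $\Gamma$,*
$$\mathcal G_1=(2/\theta)^{4k}\big(1+O(|\theta|^{1-\sigma_1})\big).$$
*If $\tau\ge0$, then $\operatorname{Im}(\omega+i\pi)\gtrsim1/N$ and*
$$|\mathcal G_2|\lesssim|\theta|^{1-4k}\big(|Z(\omega+i\pi)|+N^{4k-3/2}\big)\lesssim|\theta|^{1/2}x^{1/2-4k}.\tag{2.5}$$

*Proof.* We have $a:=\operatorname{Re}\omega\ge1$ and $e^{-a/2}\asymp|\theta|$. For $\tau\ge0$ we also have $\operatorname{Im}(\omega+i\pi)=2\arctan\frac{\sin(x/2)}{\sinh(\tau/2)}$.

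For $t\le1$, use
$$P_{s-1}(\cosh\omega)=\frac\omega{2\pi}\int_{-1}^1\frac{e^{(s-1/2)\omega u}\,du}{\sqrt{\sinh\frac{(1+u)\omega}2\,\sinh\frac{(1-u)\omega}2}}$$
and $|\sinh w|\ge\sinh\operatorname{Re}w$. This gives $|P_{s-1}(\cosh\omega)|\lesssim P_{\sigma-1}(\cosh a)\lesssim\min(1,ae^{-(1-\sigma)a})$. The claims about $\mathcal G_1$ follow, the main term coming from $r=0$.

For $t>1$, use
$$P_{-1/2+it}(\cosh\omega)=\sum_\pm\frac{\Gamma(\pm it)}{\sqrt\pi\,\Gamma(\frac12\pm it)}e^{(\pm it-1/2)\omega}\,{}_2F_1\big(\tfrac12,\tfrac12\mp it;1\mp it;e^{-2\omega}\big).$$
Comparing Taylor coefficients shows that the last factor is $(1-e^{-2\omega})^{-1/2}+O(1/t)$. Stirling's formula and (2.4) now give (2.5). ∎

Let $\mathcal D_j$ be the integral in (2.3) with $\mathcal G_j$ in place of $\mathcal G$. Put $c_k=4\pi/((2k-1)!)^2$. For $|\tau|\le1$, Lemma 2.2 gives
$$\mathcal D=\mathcal D_1+\mathcal D_2+O(1),\qquad|\mathcal D_1|\lesssim|\theta|^{1-4k},\qquad|\mathcal D_2|\lesssim|\theta|x^{1-4k},\tag{2.6}$$
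and, for fixed $\Gamma$,
$$\mathcal D_1=\tfrac12c_k(4k-2)!\,\theta^{1-4k}\big(1+O(|\theta|^{1-\sigma_1})\big).\tag{2.7}$$
Indeed $\mathcal K=(\theta+u)(u(2\theta+u))^{-1/2}(1+O(|\theta+u|^2))$, so the constant in (2.7) is $2^{4k}\int_1^\infty v^{1-4k}(v^2-1)^{-1/2}\,dv$.

## 3. Strategy and heuristics

Nothing in this section is used in the proofs.

With $x=1/T$, the integral (2.1) samples $F$ at four points at distance about $1/T$ from the boundary. To isolate the spectrum near $T$, one integrates against $e^{iT\tau}$, and $\tau$ is a function of the cross-ratio of the four boundary points. The result is an oscillatory sum of about $T^4$ terms.

A small deformation $\delta$ of $\Gamma$ moves the boundary by $\delta\cdot V$, for a vector field $V$ that is far from affine at every scale. The sampled values of $F$ barely change, but the phases change by amounts of order $T|\delta|$.

For Theorem 1.1, we show that a fixed lattice has very few spectral windows of nearly Weyl size. Deformations slightly larger than $1/T$ create no new such windows, and most of them spread out the mass inside each existing one.

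For Theorem 1.2, we use that a sparse surface can be deformed independently in many small discs. This makes the phases at each scale behave like independent variables, and the sum exhibits nearly square-root cancellation.

## 4. Deforming the lattice

We use standard Teichmüller theory [AB], [IT]. Let $d=\dim_{\mathbf R}\mathcal T>0$. At a given $\Gamma_*$, choose invariant Beltrami differentials $\mu_1,\dots,\mu_d$ representing a basis of the tangent space, and extend them to $\mathbf C$ by reflection. For small $\delta\in\mathbf C^d$, let $w_\delta$ be the quasiconformal map with coefficient $\sum\delta_j\mu_j$ that fixes $0,1,\infty$. It is holomorphic in $\delta$, and for real $\delta$ the groups $w_\delta\Gamma_*w_\delta^{-1}$ form a chart of $\mathcal T$.

*Fix a small closed real ball $U$ in such a chart.* Countably many such balls cover $\mathcal T$. Fix a compact $\Omega\subset G$ containing a fundamental domain for each lattice near $U$. The spaces of weight $2k$ forms are kernels, of constant dimension, of a smooth family of elliptic operators. So they have bases depending smoothly on $\delta$.

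Given a *centre* $\delta_0\in U$ with lattice $\Gamma$, put $h_\delta=w_{\delta_0+\delta}w_{\delta_0}^{-1}$ and $\Gamma_\delta=h_\delta\Gamma h_\delta^{-1}$. For $y\in G$, let $\Psi_\delta(y)$ be the Möbius map for which
$$h_\delta^y=\Psi_\delta(y)^{-1}h_\delta\,y$$
fixes $0,1,\infty$. Then $h_\delta^y$ depends only on $\Gamma y$. For $y\in\Omega$, the element $\iota_\delta=y^{-1}\Psi_\delta(y)$ is holomorphic in $\delta$ and equals $1+O(|\delta|)$.

Let $V^y=\nabla_\delta h_\delta^y|_{\delta=0}\colon\mathbf R\to\mathbf R^d$. A $\Gamma$-invariant Beltrami differential $\mu$ on $\mathbf H$ determines a tangent vector of length $O(\|\mu\|_\infty)$, linearly in $\mu$. The component of $V^y$ along this vector is
$$V^y(u)[\mu]=-\frac2\pi\operatorname{Re}\int_{\mathbf H}(y^*\mu)(z)\,\mathcal Q(z,u)\,dA(z),\qquad\mathcal Q(z,u)=\frac1{z-u}-\frac{1-u}z-\frac u{z-1}.\tag{4.1}$$
The map $u\mapsto\mathcal Q(\cdot,u)$ is continuous from $[0,1]$ to $L^1(\mathbf H)$. As $y$ and the centre vary, the functions $V^y|_{[0,1]}$ form a compact subset of $C([0,1],\mathbf R^d)$.

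For $J=[\alpha,\beta]$, let $y_J(u)=\alpha+u|J|$. Then $\Psi_\delta(yy_J)=\Psi_\delta(y)y_{h^y_\delta(J)}$, and differentiating gives
$$V^y(y_Ju)=(1-u)V^y(\alpha)+uV^y(\beta)+|J|\,V^{yy_J}(u).\tag{4.2}$$

The boundary map is singular, so we replace it by an interpolation. Fix $y$ and $x\in[T^{-1},T^{-1/2}]$. Let $\tilde h_\delta$ be the piecewise affine map that agrees with $h_\delta^y$ at the nodes $\sinh(jx)$, $j\in\mathbf Z$. If $\xi$ lies in the node interval $[\alpha,\beta]$, whose length is $\asymp x(1+|\xi|)$, let $A_\delta(\xi)$ be the affine map $z\mapsto\tilde h_\delta(\xi)+z(h_\delta^y\beta-h^y_\delta\alpha)$.

**Lemma 4.1.** *The following hold uniformly in $y$, the centre, and $\xi,\xi'\in[-T/2,T/2]$.*

*(a) For complex $\delta$ with $|\delta|\log T$ small, $\tilde h_\delta\xi-\tilde h_\delta\xi'=(\xi-\xi')(1+O(|\delta|\log T))$. Also $|V^y(\xi)-V^y(\xi')|\lesssim|\xi-\xi'|\log T$ if $|\xi-\xi'|\ge T^{-2}$.*

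*(b) $\nabla_\delta\tilde h_\delta(\xi)|_{\delta=0}=V^y(\xi)+O(x(1+|\xi|))$.*

*(c) Let $F_\delta\in C^\infty(\Gamma_\delta\backslash G)$ be a smooth family. Then $F_\delta(\Psi_\delta(y)A_\delta(\xi)M)$ has bounded derivatives of all orders in $(\delta,M)$, for small real $\delta$ and $M$ in a compact subset of $G$.*

*Proof.* Suppose $|\xi-\xi'|\ge T^{-2}$. On a fixed complex ball, the quotient $(h_\delta^y\xi-h_\delta^y\xi')/(\xi-\xi')$ is holomorphic and nonzero, and it equals $1$ at $\delta=0$. It is at most $T^{O(1)}$, since normalized quasiconformal maps grow polynomially. By Borel–Carathéodory its logarithm is $O(|\delta|\log T)$. This bounds the increments of $V^y$ and all slopes of $\tilde h_\delta$, proving (a).

Part (b) follows from (4.2).

For (c), $\Psi_\delta(y)A_\delta(\xi)$ is $\Psi_\delta(yy_J)$ times a fixed translation of size at most $1$. The function $F_\delta(\Psi_\delta(y')M)$ depends only on $\Gamma y'$, so we may take $y'\in\Omega$. ∎

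## 5. Proofs of the main theorems assuming results below

*From now on $T$ is a large power of $2$.* It suffices to work in $U$ with a fixed $k$.

### 5.1. Sub-Weyl bound

**Proposition 5.1 (Large values).** *There is $C$ such that, if $1\le H\le T$ and $A\ge CTH$, the set $\{t\in[T,2T]:\mathcal M(t,H)\ge A\}$ is covered by $O(T^4A^{-3})$ intervals of length $H$. In particular, $\mathcal M(t,H)\lesssim T^{4/3}+TH$ for $t\in[T,2T]$.*

For a smooth family $f_\delta$ of normalized forms, let $\mathcal M_\delta$ be the corresponding sum. Put $X=T^{1/100}$.

**Proposition 5.2 (Averaging one window).** *There is $c\in(0,1]$, depending only on $U$, with the following property. Fix $0<\eta\le10^{-3}$. Take any centre and any $t_0\in[T,2T]$, and put $\mathcal M^+=\mathcal M_0(t_0,2X^4T^\eta)+1$. Then for real $|\delta|\le X/T$,*
$$\sup_{|t-t_0|\le X^4}\mathcal M_\delta(t,1)\le a(\delta)+O(T^{4/3}X^{-1}),$$
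*where $0\le a(\delta)\lesssim\mathcal M^+$, and the mean of $a$ over the ball $|\delta|\le X/T$ is $O(X^{-c}\mathcal M^+)$.*

*Proof of Theorem 1.1.* By polarization, finitely many families $f_\delta$ suffice. Let $\eta=c/1000$. Fix a centre, and let $t_0$ run through a maximal $X^4$-separated subset of $[T,2T]$.

If $\mathcal M^+\le T^{4/3-2\eta}$, then the supremum in Proposition 5.2 is $O(T^{4/3-\eta})$ on the whole ball. By Proposition 5.1, only $O(T^{7\eta})$ values of $t_0$ remain, and for these $\mathcal M^+\lesssim T^{4/3}$. For each of them, Markov's inequality gives $a(\delta)\le T^{4/3-\eta}$ outside a proportion $O(X^{-c}T^\eta)=O(T^{-9\eta})$ of the ball.

Cover $U$ by such balls with bounded overlap. Outside a set of measure $O(T^{-2\eta})$, we get $\mathcal M(t,1)\lesssim T^{4/3-\eta}$ for all $t\in[T,2T]$. The Borel–Cantelli lemma finishes the proof. ∎

### 5.2. Lindelöf on average

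Put $\epsilon=1/300$. Fix an even smooth $\chi$ supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$.

**Proposition 5.3 (Cancellation in the four-point function).** *For every $\ell$ there is $R$ such that, for almost every $(\ell,R)$-sparse $\Gamma$ and every $f$,*
$$\Big|\int\mathcal G(x+i\tau)\,\chi\Big(\frac{\tau-\tau_0}Y\Big)e^{i\lambda\tau}\,d\tau\Big|\lesssim_\Gamma x^{-4k}\,Y(TY)^{-2}\,T^{16\epsilon}.$$
*Here $Y=\min(1,\tau_0)$, and the bound is uniform for $T^{-1}\le x\le T^{-1+\epsilon}$, $T^{-2/3}\le\tau_0\le\frac\epsilon3\log T$ and $T/2\le\lambda\le3T$.*

*Proof of Theorem 1.2.* Fix such a $\Gamma$. Choose $h(t)=\int\hat h(\tau)e^{-it\tau}d\tau$, with $\hat h$ smooth and supported in $[-1,1]$, so that $h\ge0$, $\int h=1$, and $h>0$ on $[-1,1]$. Put $L=\frac\epsilon4\log T$. For $\lambda\in[T,2T]$, consider
$$I=\int\mathcal D(T^{-1}+i\tau)\hat h(\tau/L)e^{i\lambda\tau}d\tau=\frac12\sum_{t_r>1}\widetilde C_r^2t_r^{4k-3}e^{-t_r/T}\,L\,h(L(t_r-\lambda)).$$
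Insert a smooth partition of unity in $\tau$. Its first piece is supported in $|\tau|\le4T^{-2/3}$ and equals $1$ on $|\tau|\le2T^{-2/3}$. Each of the other $O(\log T)$ pieces is smooth at a scale $Y=\min(1,\tau_0)$, and is supported where $\chi((|\tau|-\tau_0)/Y)=1$.

On the first piece, use (2.6) and (2.7). Replacing the cutoff and $\hat h(\tau/L)$ by $\hat h(0)=1/2\pi$ costs $O(T^{4k-7/3})$, and so does $\mathcal D_2$. Since
$$\int(T^{-1}+i\tau)^{1-4k}e^{i\lambda\tau}d\tau=\frac{2\pi\lambda^{4k-2}e^{-\lambda/T}}{(4k-2)!},$$
this piece contributes $\frac12c_k\lambda^{4k-2}e^{-\lambda/T}+O(T^{4k-2-\eta})$.

On the other pieces, use (2.3). By conjugation we may assume $\tau>0$. Integration by parts in $\tau$ shows that $\mathcal R$ contributes negligibly. So does the range $u\ge\frac12T^{-1+\epsilon}$, because $\partial_\tau^j\mathcal G(x+i\tau)\lesssim_jx^{-4k-j}$ by Cauchy's estimates.

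For smaller $u$, the product of $\mathcal K$, $\hat h(\tau/L)$ and the cutoff is smooth at scale $Y$, and has size $O(u^{-1/2}Y^{1/2}T^\epsilon)$. Write it as a Fourier integral in $\tau$; frequencies above $T/2$ are negligible. Proposition 5.3 then bounds the piece by
$$Y^{3/2}(TY)^{-2}T^{17\epsilon}\int_0^\infty u^{-1/2}(T^{-1}+u)^{-4k}du\lesssim T^{4k-2+17\epsilon}(TY)^{-1/2}.$$
As $TY\ge T^{1/3}$, these pieces total $O(T^{4k-2-1/10})$.

With $w(t)=(t/T)^{4k-3}e^{-t/T}$, we have shown that
$$\sum_{t_r>1}\widetilde C_r^2\,w(t_r)\,L\,h(L(t_r-\lambda))=c_k\lambda\,w(\lambda)+O(T^{1-\eta}).$$
Positivity gives $\mathcal M(\lambda,1/L)\lesssim T/L$, and (1.1) follows. By (1.1) and the decay of $h$, we may replace $w(t_r)$ by $w(\lambda)$ at a cost $O(1)$. Divide by $w(\lambda)$ and integrate over $\lambda\in[a,b]\subset[T,2T]$. Using (1.1) again near the endpoints,
$$\sum_{a\le t_r\le b}\widetilde C_r^2=\tfrac12c_k(b^2-a^2)+O\big(T/L+(b-a)T^{1-\eta}\big).$$
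This gives (1.2). ∎

## 6. Large values for a fixed lattice

Here we prove Proposition 5.1. For $0<\kappa\le1$, the quantity
$$S=\sup_{N\ge1}\frac{\sum_{n\le N}\mathcal M(n,1)^2}{N^3(1+\kappa N)}$$
is finite by (2.4). Put $S_x=1+S(1+\kappa/x)$. *All constants below are independent of $\kappa$.*

We claim that for $0<x\le\frac54$ and $Y\le1$,
$$\int_{|\tau|\le Y}|\mathcal G_2(x+i\tau)|^2d\tau\lesssim S_x\,Yx^{2-8k}.\tag{6.1}$$
The range $|\tau|\le x$ is covered by (2.5). On a dyadic range $\tau\asymp Y'\ge x$, put $N=Y'/x$. There $\operatorname{Re}\omega$ is monotone in $\tau$, with derivative of size $\asymp1/Y'$. The mean value inequality for exponential sums gives, on any interval of bounded length,
$$\int|Z'(a+iv)|^2da\lesssim\sum_n\mathcal M(n,1)^2n^{8k-3}e^{-nv}\lesssim S(1+\kappa/v)\,v^{-8k}.$$
Integrate $Z'$ over $v\gtrsim1/N$ and use Minkowski's inequality. This yields $\int_{\tau\asymp Y'}|Z(\omega+i\pi)|^2d\tau\lesssim S_xY'N^{8k-2}$. With (2.5), summing over $Y'$ proves (6.1).

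Let $1\le H\le T/2$. By (6.1) and Minkowski's inequality in $u$,
$$\int_{|\tau|\le1/H}|\mathcal D_2(T^{-1}+i\tau)|^2d\tau\lesssim S_{1/T}H^{-2}T^{8k-3}.$$
With $h$ as in Section 5.2, positivity gives, for $t\in[T,2T]$,
$$\mathcal M(t,H)\lesssim HT^{3-4k}\Big|\int\mathcal D(T^{-1}+i\tau)\hat h(H\tau)e^{it\tau}d\tau\Big|.$$
Estimate $\mathcal D-\mathcal D_2$ trivially by (2.6), and $\mathcal D_2$ by Plancherel. We obtain
$$\mathcal M(t,H)\le C_0TH+e(t),\qquad\int_T^{2T}e(t)^2dt\lesssim S_{1/T}T^3.\tag{6.2}$$

For $H\ge2$, it follows that
$$\sum_{T\le n\le2T}\mathcal M(n,1)^2\lesssim\frac1H\int_T^{2T}\mathcal M(t,H)^2dt\lesssim T^3\big(H+S_{1/T}/H\big).$$
Take $H$ to be a large constant and sum dyadically. This gives $S\le O(1)+S/2$. Hence $S\lesssim1$, and letting $\kappa\to0$ shows that (6.2) holds with $1$ in place of $S_{1/T}$.

Now take $n$ disjoint windows of radius $H$, centred in $[T,2T]$, each of mass at least $A$. Put $H'=A/(2C_0T)$. If $C$ is large then $H'\ge2H$. By (2.4), after enlarging $C_0$, we may assume $H'\le T/2$. If $n(t)$ of the centres lie within $H'/2$ of $t$, then (6.2) for $H'$ gives $e(t)\ge n(t)A/2$. Therefore $nH'A^2\lesssim T^3$, that is, $n\lesssim T^4A^{-3}$. A maximal such family gives the covering. ∎

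## 7. Averaging one window over the lattice

Here we prove Proposition 5.2. Let
$$W_g(s,v)=F(gb_{s+e^v/2+i/T})\,\overline{F(gb_{s-e^v/2+i/T})}.$$
Fix nonzero smooth functions $\psi_1,\psi_2\ge0$, supported in $[-1,1]$ and $[0,1]$ respectively. Put $\psi=\psi_1(s)\psi_2(v)$ and
$$\widehat W_g(m,t)=\iint\psi\,W_g\,e^{-i(ms+tv)}\,ds\,dv.$$

**Lemma 7.1 (Local form of the spectrum).** *Let $t,t_0\asymp T$.*

*(a) If $|m|\le T^{1/4}$, then $\int_{\Gamma\backslash G}|\widehat W_g(m,t)|^2dg\gtrsim T^{-3}\mathcal M(t,1)$.*

*(b) If $1\le N\le T^{9/10}$, then*
$$\iint_{|m|,|t-t_0|\le N}\int_{\Gamma\backslash G}|\widehat W_g(m,t)|^2\,dg\,dm\,dt\lesssim NT^{-3}\big(\mathcal M(t_0,NT^\eta)+1\big).$$

*Proof.* Let $\Pi_r$ be the projection onto the representation generated by $\varphi_r$, and put $\beta=(z-\bar w)/2i$. The vector $\beta^{2k}(f|g)(z)\overline{(f|g)(w)}$ in $L^2(\Gamma\backslash G)$ is holomorphic in $(z,\bar w)$. On the diagonal it equals $\sum_rC_r\varphi_r(gz)$. So it is the sum of its projections, and the $r$th projection is the analytic continuation of $C_r\varphi_r(gz)$.

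For $t_r>1$, the vector $g\mapsto\varphi_r(gz)$ corresponds isometrically to $\pi^{-1/2}(\operatorname{Im}z/|z-b|^2)^{s_r}$ in the line model $L^2(db)$. Continue analytically and take the Fourier transform in $b$. For $t_r\asymp T$, this identifies $\Pi_rW(s,v)$ isometrically with
$$n\longmapsto a_r\widetilde C_rT^{-1}e^{ins}\beta^{1/2-2k}K_{it_r}(\beta|n|)\ \in L^2(dn),\qquad\beta=T^{-1}-\tfrac i2e^v,\quad a_r\asymp1.\tag{7.1}$$

For $|w|^2\le t$, we have $K_{it}(w)=\frac12\sum_\pm\Gamma(\mp it)(w/2)^{\pm it}(1+O(|w|^2/t))$. So for $|n|\le2T^{1/4}$,
$$K_{it_r}(\beta|n|)=a_{r,n}T^{-1/2}e^{it_rv}e^{-2t_re^{-v}/T}(1+o(1)),\qquad|a_{r,n}|\asymp1.$$
Keeping only $|t_r-t|\le1$ and $|n-m|\le1$ proves (a).

For (b), note that $|K_{it}(w)|\lesssim t^{-1/2}$ whenever $\operatorname{Re}w>0$. This follows from van der Corput's lemma applied to $\frac12\int e^{-w\cosh u+itu}du$, because at each point either the first or the second derivative of the phase has size at least $t/2$. Plancherel in $v$ then bounds the contribution of each $r$ with $|t_r-t_0|\le NT^\eta$ by $O(NT^{-3}\widetilde C_r^2)$.

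For the other $r$, use that $\beta^{2k}\Pi_rW$ is an eigenfunction of the continued Laplacian
$$-\beta^2\partial_s^2-(1+2ie^{-v}/T)^2(\partial_v^2-\partial_v),$$
with eigenvalue $\lambda_r$. The transpose of this operator sends $\phi\,e^{-i(ms+tv)}$ to $(t^2\phi+(T+m^2)\phi_1)e^{-i(ms+tv)}$, where $\phi_1$ is bounded in $C^\infty$ if $\phi$ is. Each integration by parts therefore gains $(T+m^2)/|\lambda_r-t^2|\lesssim T^{-\eta}$. Since $\sum_r\|\Pi_rW\|^2\lesssim1$, these terms are negligible in total. ∎

For $y\in\Omega$, put $B(s,v)=e^{-v}\big(V^y(s+e^v/2)-V^y(s-e^v/2)\big)$.

**Lemma 7.2 (Maximal estimate).** *There is $c>0$, depending only on $U$, such that for $|s|\le2$ and $\phi\in L^2[-1,2]$,*
$$X^{-d}\int_{|\vartheta|\le2X}\sup_{\lambda\in\mathbf R}\Big|\int\phi(v)e^{-i(\lambda v+\vartheta\cdot B(s,v))}dv\Big|^2d\vartheta\lesssim X^{-c}\|\phi\|_2^2.$$

*Proof.* Write $B(v)=B(s,v)$. By (4.2) and Lemma 4.1(a), for small $l$ and $u\in[0,1]$,
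$$l^{-1}B(v_0+lu)=(\text{affine function of }u)+\tfrac12\big(V^{y_1}(u)-V^{y_2}(1-u)\big)+O(l\log(1/l))\tag{7.2}$$
for some $y_1,y_2\in G$. The middle terms vanish at $0$ and $1$, and lie in a compact subset of $C([0,1],\mathbf R^d)$.

We claim that no middle term vanishes identically. Take $\mu$ with nonzero tangent class, and put $\mathcal V_j(\zeta)=\int_{\mathbf H}(y_j^*\mu)\mathcal Q(z,\zeta)\,dA(z)$. These functions are holomorphic in the lower half-plane and continuous up to $\mathbf R$. If the middle term vanished, (4.1) for $\mu$ and $i\mu$ would give $\mathcal V_1(u)=\mathcal V_2(1-u)$ on $[0,1]$. Then $\mathcal V_1$ would continue holomorphically across $(0,1)$. But $\mathcal V_1'''$ is a nonzero weight $4$ form for a cocompact lattice; up to a constant, it is the image of $\mu$ under the derivative of the Bers embedding. So $|\operatorname{Im}\zeta|^2|\mathcal V_1'''(\zeta)|$ cannot tend to zero along a boundary interval. This proves the claim.

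Now let $\Box=B(v_1)+B(v_2)-B(v_3)-B(v_1+v_2-v_3)$, on a small cube of side $l$. Its mixed differences in $(v_1,v_2)$ involve only the last term. By the claim and compactness, $|\Box|\gtrsim l$ somewhere on the cube.

In fact $|\Box|\gtrsim l$ on a whole subcube of side $l/K_0$, for a fixed integer $K_0$. To see this, rescale $\Box/l$ to the unit cube. By (7.2), it is an affine function, plus a member of a bounded equicontinuous family, plus $o(1)$. If the affine part has large gradient, use a subcube at a suitable corner. Otherwise, use equicontinuity. Discarding such subcubes at successive scales gives
$$\operatorname{vol}\{(v_1,v_2,v_3)\in[-1,2]^3:|\Box|\le1/X\}\lesssim X^{-c'}$$
for some $c'>0$.

Normalize $\|\phi\|_2=1$. The part of $\phi$ where $|\phi|>\Lambda$ has $L^1$ norm at most $1/\Lambda$. For the rest, Bernstein's inequality bounds the fourth power of the supremum by the integral of the fourth power over $\lambda$. Expand this by Plancherel. Then average in $\vartheta$ against a majorant of the ball whose Fourier transform is supported in the ball of radius $1/X$. The result is $O(\Lambda^4X^{-c'})$. Choose $\Lambda=X^{c'/8}$. ∎

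*Proof of Proposition 5.2.* Let $|\delta|\le X/T$ and $|\lambda|\le X^4$. By Lemma 7.1(a) for $\Gamma_\delta$,
$$\mathcal M_\delta(t_0+\lambda,1)\lesssim T^3X^{-4}\int_\Omega\int_{|m|\le X^4}|\widehat W_{\delta,y}(m,t_0+\lambda)|^2\,dm\,dy.\tag{7.3}$$

In $\widehat W_{\delta,y}$, substitute $\xi\mapsto\xi'=\iota_\delta\tilde h_\delta(\xi)$ in both variables $\xi=s\pm e^v/2$, taking $x=1/T$. We have $yb_{\xi'+i/T}=\Psi_\delta(y)A_\delta(\xi)M_\delta$, where $M_\delta=M_0+O(|\delta|\log T)$ and $M_0$ is bounded. So by Lemma 4.1, $W_{\delta,y}$ becomes $W_{0,y}+O(|\delta|\log T)$.

The Jacobian is $1+O(|\delta|\log T)$, and $s$ moves by $O(|\delta|)$. The variable $v$ becomes
$$v+\delta\cdot(B(s,v)+B_0(s))+O(X^2T^{-2}),$$
where $B_0$ is a bounded affine function coming from $\iota_\delta$.

Let $\psi'$ be a smooth cutoff supported in $[-2,2]\times[-1,2]$ and equal to $1$ on the support of $\psi$. Put $\Phi_y=\psi W_{0,y}e^{-it_0v}$ and $E_\delta=\psi'e^{-it_0\delta\cdot(B+B_0)}$. We have shown that
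$$\widehat W_{\delta,y}(m,t_0+\lambda)=\widehat{\Phi_yE_\delta}(m,\lambda)+O(X^5/T).$$
The error contributes $O(T^{11/10})$ to (7.3).

Decompose $\Phi_y=\Phi_y^{\mathrm{low}}+\sum_N\Phi_y^N$ by frequency, measured in the maximum norm. Here $\Phi_y^{\mathrm{low}}$ has frequencies at most $2X^4$, and $\Phi_y^N$ has frequencies in $(N,2N]$, for dyadic multiples $N$ of $2X^4$.

Since $B$ is log-Lipschitz, the part of $E_\delta$ with frequencies above $N/2$ has $L^2$ norm $O(XN^{-1}\log N)$. Hence $|\widehat{\Phi_y^NE_\delta}(m,\lambda)|\lesssim XN^{-1}\log N\,\|\Phi_y^N\|_2$. For $2N\le T^{9/10}$, Lemma 7.1(b) and Proposition 5.1 give
$$\int_\Omega\|\Phi_y^N\|_2^2\,dy\lesssim NT^{-5/3}+N^2T^{-2+\eta}.$$
For larger $N$, use $\|\Phi_y\|_2\lesssim1$. By Minkowski's inequality, all the $\Phi_y^N$ together contribute
$$O\big(T^{4/3}X^{-2}\log^2T+X^2T^{6/5}\log^2T\big)=O(T^{4/3}X^{-1})$$
to (7.3).

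By Plancherel in $s$, the low part contributes at most a constant multiple of
$$T^3X^{-4}\int_\Omega\int\sup_\lambda\Big|\int\Phi_y^{\mathrm{low}}E_\delta\,e^{-i\lambda v}dv\Big|^2ds\,dy.$$
Let $a(\delta)$ be that multiple. Lemma 7.1(b) gives $T^3X^{-4}\int_\Omega\|\Phi_y^{\mathrm{low}}\|_2^2\,dy\lesssim\mathcal M^+$. So $a(\delta)\lesssim\mathcal M^+$ by Cauchy–Schwarz. Lemma 7.2, with $\vartheta=t_0\delta$, bounds the mean of $a$. ∎

## 8. Averaging the four-point function over the lattice

Here we prove Proposition 5.3. Expand $f$ in a smoothly varying basis. By (2.1), it suffices to bound
$$I(\delta)=\int_{\Gamma_\delta\backslash G}\int\chi\Big(\frac{\tau-\tau_0}Y\Big)e^{i\lambda\tau}\prod_{i=1}^4F_{i,\delta}(gb_{p_i})\,d\tau\,dg$$
for smooth families $F_{i,\delta}$. Put $q=2000$ and $\Delta=T^{-5\epsilon}$. Fix a smooth weight $w\ge0$ at scale $\Delta$, supported in $|\delta|\le2\Delta$, with $w\ge\Delta^{-d}$ on $|\delta|\le\Delta$ and $\int w\lesssim1$. *In this section $\|\cdot\|$ is the norm of $L^{2q}(w\,d\delta)$.* We will show that, at every sparse centre,
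$$\|I\|\lesssim Y(TY)^{-2}T^{15\epsilon}.\tag{8.1}$$

This implies the proposition. Cover the sparse points of $U$ by $O(\Delta^{-d})$ balls of radius $\Delta$ with sparse centres. By Markov's inequality, $|I|\le Y(TY)^{-2}T^{16\epsilon}$ outside a set of measure $O(T^{-2q\epsilon})=O(T^{-13})$. The integral $I$ is $O(T)$-Lipschitz in $(x,\tau_0,\lambda)$, so it suffices to use a $T^{-3}$-net of these parameters. Such a net has $O(T^{11})$ points, and Borel–Cantelli applies.

### 8.1. Boundary coordinates

Put $\xi^*(\tau)=(1,-1,-e^\tau,e^\tau)$ and $\xi_{ij}=\xi_i-\xi_j$. We replace $(g,\tau)$ by the quadruple $\xi=g\xi^*(\tau)$. Then
$$\sinh^2\frac\tau2=\frac{\xi_{14}\xi_{23}}{\xi_{12}\xi_{34}},\qquad d\nu:=dg\,d\tau=\mathrm{const}\cdot\frac{\tanh(\tau/2)\,d\xi}{|\xi_{12}\xi_{14}\xi_{23}\xi_{34}|},\qquad|\partial_i\tau|=\frac1{2|\xi_i^*|\,g'(\xi_i^*)}.\tag{8.2}$$
The formula for $\nu$ follows from the expression $d\xi_1d\xi_2d\xi_4/|\xi_{12}\xi_{14}\xi_{24}|$ for Haar measure on triples.

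Call $\xi$ *admissible* if $g=1+O(T^{-\epsilon})$ and $|\tau-\tau_0|\le Y/2$. Put $m_1=m_2=1$ and $m_3=m_4=e^{\tau_0}$. At admissible points, $\frac14\le m_i|\partial_i\tau|\le1$ and $|\xi_{ij}|\gtrsim Y(m_i+m_j)$.

Let $\xi$ be admissible and $\kappa$ small. Consider the convex set of $\zeta\in\mathbf C^4$ with $|\zeta_1-\xi_1|\le\kappa$ and $|\zeta_{ij}-\xi_{ij}|\le\kappa|\xi_{ij}|$. On it, $\tau$, $g$ and the density of $\nu$ extend holomorphically, with
$$\tau(\zeta)=\tau(\xi)+O(\kappa Y),\qquad g(\zeta)=g(\xi)+O(\kappa),\qquad|\partial_i\tau(\zeta)|\lesssim1/m_i,\tag{8.3}$$
and the density changes by a factor $1+O(\kappa)$. For $\tau$ and the density this follows from (8.2) and Cauchy's estimates. For $g$, put $D_{ij}=\zeta_{ij}/\xi^*_{ij}(\tau(\zeta))$. Then $g$ is determined by
$$g(1)=\zeta_1,\qquad g'(1)=D_{12}D_{14}/D_{24},\qquad g''(1)/g'(1)=g'(1)/D_{12}-1.$$

Choose a smooth bump $\phi$ on $G$ at scale $T^{-\epsilon}$ about the identity, with $\int\phi=1$. By right invariance of Haar measure, $|I|\le\int_\Omega|S^y|\,dy$, where
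$$S^y(\delta)=\int_G\int\phi(\iota_\delta g)\,\chi\Big(\frac{\tau-\tau_0}Y\Big)e^{i\lambda\tau}\prod_iF_{i,\delta}(\Psi_\delta(y)gb_{p_i})\,d\tau\,dg.$$
*Fix $y\in\Omega$.* The substitution $g\xi^*(\tau)=\tilde h_\delta\xi$ gives
$$S^y(\delta)=\int a(\xi,\delta)e^{i\lambda\tau(\tilde h_\delta\xi)}d\nu(\xi).$$

Tile $\mathbf R^4$ by boxes with sides $m_ir_0$, where $r_0=YT^{-\epsilon}$. Keep those that meet the support of $a(\cdot,\delta)$ for some $|\delta|\le2\Delta$. By Lemma 4.1(a) and (8.3), these boxes consist of admissible points, and their total $\nu$-measure is $O(YT^{-3\epsilon})$. On them,
$$|\partial_\delta^\alpha a|\lesssim_\alpha T^{3\epsilon}T^{2\epsilon|\alpha|}.\tag{8.4}$$

To prove (8.4), let $\delta$ be complex with $|\delta|\le T^{-2\epsilon}$. Then $T^\epsilon(\iota_\delta g-1)$, $(\tau-\tau_0)/Y$ and the Jacobian are bounded holomorphic functions of $\delta$. Next write $b_{p_i}=n_ib_i$, where $n_i(z)=\xi_i^*+x|\xi_i^*|z$, and $b_i$ is bounded and depends only on $x$. The Möbius map $M_i=A_\delta(\xi_i)^{-1}gn_i$ is holomorphic in $\delta$, and it satisfies $M_i(0)=0$, $|M_i'(0)|\asymp1$ and $M_i''(0)=O(1)$. So it is bounded. Cauchy's estimates and Lemma 4.1(c) now give (8.4).

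For a subbox $Q$ of a retained box, let $S_Q(\delta)$ be the integral over $Q$.

### 8.2. One step

For an interval $J$, put $p(J)=yy_J(i)\in\mathbf H$. Let $K$ be an integer and $\rho>0$. In *round $n$* we cut each side of a box into $K$ equal parts, in the order $i=1,2,3,4$. Put $r=r_0K^{-n}$. Just before side $i$ of $Q=\prod J_j$ is cut, we have $|J_j|=m_jr$ for $j\ge i$, and $|J_j|=m_jr/K$ for $j<i$.

Call this cut *bad* if either of the following holds, and *good* otherwise:

- $d(p(J_i),\gamma p(J_i))\le2\rho$ for some $\gamma\in\Gamma\setminus\{1\}$;
- $d(p(J_i),\Gamma p(J_j))\le2\rho$ for some $j>i$.

**Lemma 8.1 (Good cuts).** *There is an absolute constant $C_1\ge1$, and for each $K$ a number $\rho=\rho(K)$, with the following property. If $r\ge T^{-1+6\epsilon}$ and a good cut divides $Q$ into $Q_0,\dots,Q_{K-1}$, then up to a negligible error,*
$$\|S_Q\|^2\le C_1\sum_j\|S_{Q_j}\|^2.$$

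*Proof.* **Local deformations.** Fix a smooth real function $P$ on $\mathbf C$ with $P(\bar z)=P(z)$. Take it equal to $1$ on $[0,1]$ and supported in $(-1,2)\times(-1,1)$. Put $P_j(z)=K^{-1}P(Kz-j)$, $B_1=\|\bar\partial P\|_\infty$ and $\epsilon_1=1/(200q)$.

By compactness there is a finite set $\mathcal N\subset[0,1]$, independent of $K$, such that each $\mathcal Q(\cdot,u)$ is within $\epsilon_1/B_1$ in $L^1$ of some $\mathcal Q(\cdot,u')$ with $u'\in\mathcal N$. Choose $\rho$ so that every $\mathcal Q(\cdot,u)$ has $L^1$ norm at most $\epsilon_1/(B_1K)$ outside the hyperbolic ball of radius $\rho$ about the point $i$.

Restrict $j$ to one residue class mod $3$, so that the $P_j$ have disjoint supports. For a real vector $c=(c_j)$ with $|c|\le1$, define $\mu_c$ on the ball of radius $\rho$ about $p(J_i)$ by
$$(yy_{J_i})^*\mu_c=\sum_jc_j\bar\partial P_j.$$
Since the cut is good, the $\Gamma$-translates of this ball are disjoint. Extend $\mu_c$ invariantly to them, and by zero elsewhere. Then $\|\mu_c\|_\infty\le B_1$.

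Write $V_l=V^{yy_{J_l}}$. Formula (4.1) and the Cauchy–Pompeiu formula give the following for $u\in[0,1]$.

- For the side being cut, $V_i(u)[\mu_c]$ is within $2\epsilon_1/K$ of $\sum_jc_j\big(P_j(u)-(1-u)P_j(0)-uP_j(1)\big)$.
- For $l>i$, we have $|V_l(u)[\mu_c]|\le\epsilon_1/K$, because $\mu_c$ vanishes within distance $\rho$ of $p(J_l)$.
- For $l<i$, the value $V_l(u)[\mu_c]$ is within $\epsilon_1$ of $V_l(u')[\mu_c]$, for some $u'\in\mathcal N$ depending only on $u$.

**The gradient of the phase.** Let $\xi\in Q$, and write $\xi_l=y_{J_l}(u_l)$. By Lemma 4.1(b), the derivative of $\tau(\tilde h_\delta\xi)$ at $\delta=0$ along $\mu_c$ is $\sum_l\partial_l\tau(\xi)V^y(\xi_l)[\mu_c]+O(x)$. Insert (4.2), and let $L_l$ denote its affine part on $J_l$. By (8.2), these affine parts contribute
$$\tanh\frac\tau2\sum\pm\frac{L_l(\xi_l)-L_{l'}(\xi_{l'})}{\xi_{ll'}},$$
summed over the four pairs in the cross-ratio. By Lemma 4.1(a), this expression is holomorphic and $O(Y\log T)$ on a polydisc with radii $\asymp Ym_l$. So on $Q$ it is affine in $\xi$, up to $O(r^2Y^{-1}\log T)=o(r)$. Its five coefficients are linear in $c$.

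The remaining part is $\sum_la_lV_l(u_l)[\mu_c]+o(r)$, where $a_l=|J_l|\,\partial_l\tau$ is evaluated at a corner of $Q$. We have $r/4\le|a_l|\le r$ for $l\ge i$, and $|a_l|\le r/K$ for $l<i$.

Combining these facts, we find a subspace $E$ of the space of vectors $c$, with $\dim E\le7+3|\mathcal N|$, such that for large $T$,
$$\Big|\partial_{\mu_c}\tau(\tilde h_\delta\xi)\big|_{\delta=0}-\frac{a_i}Kc_j\Big|\le\frac{6\epsilon_1r}K\qquad(\xi\in Q_j,\ c\perp E,\ |c|\le1).\tag{8.5}$$

**Orthogonality.** Let $\mathbf e_j$ be the standard basis vectors. Call $j$ *exceptional* if the projection of $\mathbf e_j$ to $E$ has length greater than $1/(4q)$. At most $16q^2\dim E$ indices are exceptional.

Expand the $2q$th power of the norm of $\sum S_{Q_j}$, summed over the non-exceptional $j$ in our residue class. Take a term with indices $j_1,\dots,j_{2q}$ for which
$$z=\sum_{n\le q}\mathbf e_{j_n}-\sum_{n>q}\mathbf e_{j_n}\ne0.$$
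The component of $z$ orthogonal to $E$ has length at least $\frac12$. Let $c$ be the unit vector in its direction. For $\xi^n\in Q_{j_n}$, put $\Theta(\delta)=\sum_n\pm\tau(\tilde h_\delta\xi^n)$, with the same signs as in $z$. Then (8.5) gives
$$|\partial_{\mu_c}\Theta(0)|\ge\Big(\frac18-12q\epsilon_1\Big)\frac rK\gtrsim r.$$

By (8.3), $\Theta$ is holomorphic and $O(r)$ for $|\delta|\le T^{-2\epsilon}$. Hence its derivatives of order $n\ge2$ are $O(rT^{-\epsilon}\Delta^{1-n})$ on the support of $w$. In view of (8.4), each integration by parts in $\delta$ gains a factor $(\lambda r\Delta)^{-1}\lesssim T^{-\epsilon}$. So this term is negligible.

In the terms with $z=0$, the last $q$ indices are a permutation of the first $q$. These terms total at most $q!\,(\sum_j\|S_{Q_j}\|^2)^q$. Finally, apply Cauchy–Schwarz to the three residue classes and the exceptional indices. The resulting constant $C_1$ depends only on $q$ and $|\mathcal N|$. ∎

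At a bad cut we use only the trivial bound $\|S_Q\|^2\le K\sum_j\|S_{Q_j}\|^2$.

### 8.3. Iteration

Fix $K$ with $K^\epsilon\ge(2C_1)^2$, and put $\rho=\rho(K)$. Perform $n$ rounds on a retained box $Q^0$, where $n$ is maximal with $r_0K^{-n}\ge T^{-1+6\epsilon}$. For a final box $Q$, let $\beta_i(Q)$ count the bad cuts of side $i$ in its ancestry. Up to a negligible error,
$$\|S_{Q^0}\|^2\le C_1^{4n}\sum_QK^{\beta_1(Q)+\dots+\beta_4(Q)}\|S_Q\|^2.\tag{8.6}$$

**Lemma 8.2 (Bad cuts are rare).** *If $R$ is large in terms of $\ell$ and the centre is $(\ell,R)$-sparse, then the mean of $K^{\beta_1+\dots+\beta_4}$ over the final boxes is $O(16^n)$.*

*Proof.* The count $\beta_i$ depends only on sides $i,\dots,4$. We average over side $1$ first, then side $2$, and so on. It therefore suffices to show that, with the later sides fixed, the mean of $K^{\beta_i}$ is $O(2^n)$.

Group the rounds into blocks of length $L$. Condition on the interval $J$ reached at the start of a block. For its descendants $J'$ after $m<L$ rounds, the points $p(J')$ lie within $D=L\log K+1$ of $p(J)$. They are evenly spaced along a horocycle, at unit horocyclic distance. Take $R=2D+4\rho$. We claim that at most $C_2L$ of these descendants give bad cuts, where $C_2$ depends only on $K,\rho,\ell$.

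Suppose first that $d(p(J'),\gamma p(J'))\le2\rho$ with $\gamma\ne1$. Then $d(p(J),\gamma p(J))\le R$, so all such $\gamma$ share one axis. Their translation lengths exceed $\ell$, so $p(J')$ lies within $O_{\rho,\ell}(1)$ of that axis. A bounded neighbourhood of a geodesic contains only boundedly many of our points.

Next consider the orbit of the point attached to a later side. Its points within $D+2\rho$ of $p(J)$ are at mutual distance at most $R$. They therefore lie in one orbit of a cyclic group, and number $O(1+R/\ell)$. Each is within $2\rho$ of only $O_\rho(1)$ of the $p(J')$. This proves the claim.

If the last bad cut in the block occurs after $m$ rounds, the block has weight at most $K^{m+1}$. This happens with probability at most $C_2LK^{-m}$. So the conditional mean weight of the block is at most $1+C_2KL^2$, which is at most $2^L$ for $L$ large in terms of $\ell$. Multiply over the blocks. ∎

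There are $K^{4n}$ final boxes. By (8.4), each satisfies $\|S_Q\|\lesssim T^{3\epsilon}K^{-4n}\nu(Q^0)$. So (8.6) and Lemma 8.2 give
$$\|S_{Q^0}\|\lesssim(2C_1)^{2n}K^{-2n}T^{3\epsilon}\nu(Q^0).$$
Here $(2C_1)^{2n}\le K^{\epsilon n}\le T^\epsilon$, and $K^{-n}\lesssim T^{7\epsilon}/(TY)$. Sum over the retained boxes, whose total measure is $O(YT^{-3\epsilon})$, and integrate over $y\in\Omega$. This proves (8.1), and hence Proposition 5.3. ∎
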